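\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathscr H^1}
\newcommand{\Le}{\mathscr L}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Quasi-entropy solutions with continuous flux]{On the concentration of entropy production and the chain rule for quasi-entropy solutions to 1d scalar balance laws with continuous flux}
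\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute all entropy productions of a bounded quasi-entropy solution to a scalar balance law in one space dimension. The flux is only assumed to be continuous, and the source is a measure. Each production is the sum of a jump term on a $1$-rectifiable set and a multiple of the source, given by an averaged chain rule. In particular the kinetic measure can be taken concentrated on countably many Lipschitz curves. Ancona, Marconi and Talamini obtained concentration for $C^2$ weakly genuinely nonlinear fluxes; we remove both assumptions. If the flux is affine on no interval, we recover Vol'pert's formula with strong traces and Lebesgue values. This last condition on the flux is also necessary.
\end{abstract}
\maketitle

\section{Introduction}
Let $u$ be a bounded solution of the scalar balance law
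\begin{equation}\label{eq:law}
\partial_tu+\partial_xf(u)=m\qquad\text{in an open set }\Omega\subset\R^2,
\end{equation}
where $m$ is a locally finite measure. To an entropy--entropy flux pair $\Phi_\eta=(\eta,q)$, $q'=\eta'f'$, one associates the entropy production $\mu_\eta=\partial_t\eta(u)+\partial_xq(u)$. We are interested in \emph{quasi-entropy solutions}, whose productions are encoded by two locally finite measures $\mu_0,\mu_1$ through the kinetic equation
\begin{equation}\label{eq:kinintro}
\partial_t\chi+f'(v)\,\partial_x\chi=\partial_v\mu_1+\mu_0,\qquad \chi(t,x,v)=\mathbf 1_{v\le u(t,x)}.
\end{equation}
Entropy solutions correspond to $\mu_0=0$ and $\mu_1\ge0$ \cite{LPT}, and finite entropy solutions to $\mu_0=0$. The term $\mu_0$ is needed, for instance, for the Riemann invariants of the isentropic Euler system with $\gamma=3$ \cite{AMT}.

If $u\in BV$ and $f$ is smooth, Vol'pert's chain rule \cite{Vol} gives
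\begin{equation}\label{eq:volpert}
\mu_\eta=\eta'(\tilde u)\,m\llcorner J^c+\big(\Phi_\eta(u^+)-\Phi_\eta(u^-)\big)\cdot n\,\Ha\llcorner J,
\end{equation}
where $J$ is the jump set, $n$ is its normal, $u^\pm$ are the traces and $\tilde u$ is the Lebesgue value of $u$. Quasi-entropy solutions need not be of bounded variation, and one asks how much of \eqref{eq:volpert} survives. For $m=0$ this is the question of concentration of the entropy production.

De Lellis, Otto and Westdickenberg \cite{DOW} constructed the rectifiable set $J$ and the traces for non-degenerate fluxes, in any dimension, leaving open the behaviour of $\mu_\eta$ on $J^c$. For entropy solutions in one space dimension, concentration was proved by De Lellis and Rivi\`ere \cite{DLR} for fluxes with finitely many inflection points, and by Bianchini and Marconi \cite{BM} for all smooth fluxes. Marconi treated finite entropy solutions of the Burgers equation \cite{Mar22} and a model in micromagnetics \cite{Mar23}. Tan, Wang and Wu \cite{TWW} have recently treated the planar eikonal equation.

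The result closest to ours is due to Ancona, Marconi and Talamini \cite[Theorem 4.5]{AMT}. They show that the $(t,x)$-marginal of $|\mu_1|$ is concentrated on a $1$-rectifiable set when the pair $(\mu_0,\mu_1)$ is minimal, $f\in C^2$, and all level sets of $f'$ are negligible. Their proof compares kinetic characteristics on the intervals where $f''\neq0$, and uses the non-degeneracy to handle the remaining values.

\subsection{Results and plan of the paper}
We assume only that $f$ is \emph{continuous}. It may be affine on intervals, or nowhere differentiable, in which case there are no characteristics and no finite speed of propagation.

In Section \ref{sec:kin} we write \eqref{eq:kinintro} in a form that makes sense for such fluxes, and we introduce the vector fields associated with the Kruzhkov entropies.

In Section \ref{sec:lag} we decompose these planar fields into curves. This representation replaces the kinetic one.

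Section \ref{sec:str} contains the main result, Theorem \ref{thm:main}. For every continuous flux and every quasi-entropy solution,
\[
\mu_\eta=\Big(\int_0^1\eta'\big(su^++(1-s)u^-\big)\dif s\Big)\,m\llcorner J^c+\big(\Phi_\eta(u^+)-\Phi_\eta(u^-)\big)\cdot n\,\Ha\llcorner J,
\]
where $J$ is $1$-rectifiable, and off $J$ the values $u^\pm$ can differ only if $f$ is affine between them. The concentration of $\mu_1$ follows (Corollary \ref{cor:conc}). For continuous fluxes it is, to our knowledge, new even for entropy solutions.

In Section \ref{sec:leb} we show that \eqref{eq:volpert} itself holds, with strong traces and Lebesgue values, if $f$ is affine on no interval.

In Section \ref{sec:app} we show that this condition is necessary, and we give an application to fluxes that depend measurably on $(t,x)$. We do not treat several space dimensions, or the Euler system with vacuum.

Several ingredients come from earlier work. Coupling two families of non-crossing curves and separating them by rational points is the strategy of \cite{Mar22}, also followed in \cite{AMT}. We take the use of Smirnov's theorem from \cite{AMT}. Stream functions are a standard tool for the planar chain rule \cite{BG}, and balances between ordered curves give $BV$ bounds in \cite{BM}. The main new points are Propositions \ref{prop:A} and \ref{prop:B} on planar fields with disjoint supports, and the way they determine the diffuse part of $\mu_\eta$.

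\section{Kinetic formulation of quasi-entropy solutions}\label{sec:kin}
From now on $f:\R\to\R$ is continuous and, after an affine change of the unknown, $u:\Omega\to[0,1]$ is a Borel function. We write $z=(t,x)$, and $A=(A^t,A^x)$ for vector fields. The open square with centre $z$ and side $2r$ is $Q_r(z)$. For $\eta\in C^2(\R)$ we set
\[
F(v)=(v,f(v)),\qquad \Phi_\eta(v)=\Big(\eta(v),\ \eta'(v)f(v)-\int_0^v\eta''f\Big),\qquad \mu_\eta=\dv\Phi_\eta(u),
\]
and $m=\dv F(u)$.

\begin{defi}\label{def:qe}
The function $u$ is a \emph{quasi-entropy solution} if there are locally finite measures $\mu_0,\mu_1$ on $\Omega\times[0,1]$ such that
\begin{equation}\label{eq:kin}
\mu_\eta=\int\eta'(v)\dif\mu_0(\cdot,v)-\int\eta''(v)\dif\mu_1(\cdot,v)\qquad\text{for all }\eta\in C^2(\R).
\end{equation}
\end{defi}

\begin{remark}
For $f\in C^1$, \eqref{eq:kin} is the weak form of \eqref{eq:kinintro}. In \cite{AMT} the definition asks that each $\mu_\eta$ be a measure, and \eqref{eq:kinintro} is derived by uniform boundedness. That principle alone yields a bounded bilinear form rather than a measure on the product, so we take \eqref{eq:kin} as the definition. Since \cite[Theorem 4.5]{AMT} is a statement about a pair $(\mu_0,\mu_1)$, all its cases are included.
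\end{remark}

For $k\in\R$ define
\[
P_k=F(u\vee k)-F(k),\qquad N_k=F(k)-F(u\wedge k),\qquad m_k=\dv P_k .
\]
The first components of these fields are $(u-k)^+$ and $(k-u)^+$. The field $P_k$ vanishes on $\{u\le k\}$, and $N_k$ on $\{u\ge k\}$. Since $P_k-N_k=F(u)-F(k)$, we have $\dv N_k=m_k-m$. Also $m_k=m$ for $k\le0$ and $m_k=0$ for $k\ge1$. For $v\in[0,1]$,
\begin{equation}\label{eq:taylor}
\Phi_\eta(v)=\Phi_\eta(0)+\eta'(0)\big(F(v)-F(0)\big)+\int_0^1\eta''(k)\big(F(v\vee k)-F(k)\big)\dif k,
\end{equation}
and therefore, in the sense of distributions,
\begin{equation}\label{eq:super}
\mu_\eta=\eta'(0)\,m+\int_0^1\eta''(k)\,m_k\dif k .
\end{equation}

\begin{prop}\label{prop:kin}
The function $u$ is a quasi-entropy solution if and only if $m$ is a locally finite measure and $\int_0^1|m_k|(U)\dif k<\infty$ for every open $U\Subset\Omega$.
\end{prop}
\begin{proof}
If the condition holds, take $\mu_0=m\otimes\delta_0$ and $\mu_1=-m_k\otimes\mathrm dk$.

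Conversely, by \eqref{eq:kin}, $m$ is the marginal of $\mu_0$ on $\Omega$. Let $\Lambda=\mu_0(\cdot\times(k,1])\otimes\mathrm dk-\mu_1$. Comparing \eqref{eq:kin} and \eqref{eq:super} gives $\int_0^1\varrho(k)m_k\dif k=\int\varrho\dif\Lambda(\cdot,k)$ for every continuous $\varrho$. So the mollifications $m_k^\eps$ in the variable $k$ satisfy $\int_0^1|m_k^\eps|(U)\dif k\le|\Lambda|(U\times[0,1])$. They converge to $m_k$ as distributions for each $k\in(0,1)$. We conclude by lower semicontinuity and Fatou's lemma.
\end{proof}

For a quasi-entropy solution, the set $K$ of levels $k$ for which $m_k$ is a locally finite measure thus has full measure in $\R$. We fix a countable dense subset $K_0\subset K$ containing $0$ and $1$.

We shall also use the following combinations. For $j<k<l$ let
\begin{equation}\label{eq:D}
D=(l-k)P_j-(l-j)P_k+(k-j)P_l,\qquad c_0=(l-j)f(k)-(l-k)f(j)-(k-j)f(l).
\end{equation}
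Then $D^t\ge0$, $D=0$ on $\{u\le j\}$, and $D=(0,c_0)$ on $\{u\ge l\}$. The field $D-(0,c_0)$ is the same combination of $N_j,N_k,N_l$. If $j,l\in K_0$ and $f$ is not affine on $[j,l]$, we can choose $k\in K_0$ with $c_0\ne0$. Suitable linear combinations $\Psi_1,\Psi_2$ of $D$ and $P_j-P_l$ then satisfy
\begin{equation}\label{eq:Psi}
\Psi_i=0\ \text{ on }\{u\le j\},\qquad \Psi_i=e_i\ \text{ on }\{u\ge l\},
\end{equation}
where $e_1=(1,0)$ and $e_2=(0,1)$.

\section{Lagrangian representation}\label{sec:lag}
\subsection{Forward fields}
Let $\DM$ be the space of bounded Borel vector fields on $\Omega$ whose divergence is a locally finite measure. If $A\in\DM$, then $|\dv A|\ll\Ha$ \cite{CF}. Hence $|\dv A|(Q_r(z))=O(r)$ as $r\to0$ for $|\dv A|$-a.e.\ $z$, by \cite[Theorem 2.56]{AFP}. By mollification, $\int A\cdot\nabla\phi=-\int\phi\dif(\dv A)$ for all $\phi\in C_c(\Omega)\cap W^{1,1}$.

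\begin{defi}
A field $A\in\DM$ is \emph{forward} if $A^t\ge0$ and for every $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{eq:fw}
|A^x|\le\eps+C_\eps A^t\qquad\text{a.e.}
\end{equation}
Two forward fields $A,B$ are \emph{disjoint} if $A^tB^t=0$ a.e.
\end{defi}

Inequality \eqref{eq:fw} forces $A=0$ a.e.\ on $\{A^t=0\}$. It is inherited by $\lambda A$ for any measurable $0\le\lambda\le1$. By compactness it holds for $A=\Phi(u)$ whenever $\Phi:[0,1]\to\R^2$ is continuous, $\Phi^t\ge0$, and $\Phi=0$ on $\{\Phi^t=0\}$. In particular $P_k$ and $N_k$ are disjoint forward fields for $k\in K$.

The map $A(z)\mapsto A(-z)$ preserves forward fields and exchanges the positive and negative parts of the divergence. Multiplication by a cut-off function also preserves forward fields. Since all our statements are local, we may assume that a field is compactly supported whenever we use its curves.

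\subsection{Existence of the representation}
We use the following form of Smirnov's theorem, \cite[Theorem C]{Smi}; see also \cite{PS}.

\begin{thm}[Smirnov]
Let $A$ be a compactly supported vector measure on $\R^2$ whose divergence is a finite measure. Assume that $\lambda A=0$ whenever $0\le\lambda\le1$ and $\dv(\lambda A)=0$. Then there is a finite positive measure on Lipschitz arcs $\Theta$, parametrized by arc length, such that $A$ and $|A|$ are the integrals of $\Theta_\sharp(\dot\Theta\Le^1)$ and $\Theta_\sharp\Le^1$. The initial and final points of the arcs have laws $(\dv A)^+$ and $(\dv A)^-$.
\end{thm}

From now on a \emph{curve} is an absolutely continuous function $\gamma:I_\gamma\to\R$ on a non-trivial compact time interval. We identify it with its graph.

\begin{prop}\label{prop:lag}
For every compactly supported forward field $A$ there is a finite positive measure $\omega_A$ on curves such that:
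\begin{enumerate}
\item $A^t\Le^2=\int(\mathrm{id},\gamma)_\sharp(\Le^1\llcorner I_\gamma)\dif\omega_A(\gamma)$;
\item $\dot\gamma(t)=(A^x/A^t)(t,\gamma(t))$ for a.e.\ $t\in I_\gamma$, for $\omega_A$-a.e.\ $\gamma$;
\item the initial and final points have laws $(\dv A)^+$ and $(\dv A)^-$.
\end{enumerate}
\end{prop}
\begin{proof}
If $\dv(\lambda A)=0$, testing with the function $t$ gives $\int\lambda A^t=0$, hence $\lambda A=0$. So Smirnov's theorem applies. As there is no cancellation of mass, almost every arc satisfies $\dot\Theta=(A/|A|)(\Theta)$ a.e. Thus $\dot\Theta^t>0$ a.e., and $\Theta^t$ has an absolutely continuous inverse. Reparametrizing by $t$ gives (1)--(3).
\end{proof}

By (1) and (2), a measure $\omega\le\omega_A$ \emph{generates} a field
\[
\tilde A\Le^2=\int(\mathrm{id},\gamma)_\sharp\big((1,\dot\gamma)\Le^1\llcorner I_\gamma\big)\dif\omega,\qquad \tilde A=\lambda A\ \text{ with }0\le\lambda\le1.
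\]
Its divergence is the law of the initial points minus the law of the final points.

\subsection{Good curves and pairings}
A curve $\gamma$ is \emph{regular} for a bounded Borel map $w$ if
\[
\lim_{h\to0}\frac1h\int_{-h}^h|w(t,\gamma(t)+s)-w(t,\gamma(t))|\dif s=0\qquad\text{for a.e.\ }t\in I_\gamma .
\]
By Proposition \ref{prop:lag}(1), $\omega_A$-a.e.\ curve spends zero time in any given $\Le^2$-null set. It is therefore regular for any given $w$, and it lies in $\{A^t>0\}$ for a.e.\ $t$. Two curves \emph{cross} if their difference takes both signs. The next lemma is the analogue of \cite[Proposition 6]{Mar22}.

\begin{lemma}\label{lem:cross}
If $A,B$ are disjoint compactly supported forward fields, then $\omega_A\otimes\omega_B$-a.e.\ pair of curves does not cross.
\end{lemma}
\begin{proof}
Almost every curve $\beta$ of $B$ is regular for $A$ and satisfies $A(t,\beta(t))=0$ for a.e.\ $t$. Fix such a $\beta$. If $\alpha$ crosses $\beta$, then for all small $h>0$
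\[
\frac1h\int_{I_\alpha\cap I_\beta}\mathbf 1_{\{0<\alpha-\beta<h\}}|\dot\alpha-\dot\beta|\dif t\ge1 .
\]
The integral of the left-hand side with respect to $\omega_A$ is
\[
\int_{I_\beta}\frac1h\int_0^h|A^x-\dot\beta(t) A^t|(t,\beta(t)+s)\dif s\dif t ,
\]
which tends to $0$ by dominated convergence. Fatou's lemma gives the claim.
\end{proof}

\begin{lemma}\label{lem:bal}
Let $V\in\DM$, and let $\alpha,\beta$ be curves on an interval $I$, regular for $V$ and contained in an open rectangle $Q\Subset\Omega$. Set
\[
w(t)=\int_{\alpha(t)}^{\beta(t)}V^t(t,x)\dif x,\qquad G_\gamma(t)=(V^x-\dot\gamma V^t)(t,\gamma(t)).
\]
Then, for $s_1,s_2\in I$ outside a null set,
\[
\Big|w(s_2)-w(s_1)+\int_{s_1}^{s_2}(G_\beta-G_\alpha)\dif t\Big|\le|\dv V|(Q).
\]
\end{lemma}
\begin{proof}
Let $\vartheta_\eps(s)=\min\{s^+/\eps,1\}$ and $\varphi\in C_c^1(\operatorname{int}I)$. Test $\dv V$ with $\varphi(t)[\vartheta_\eps(x-\alpha(t))-\vartheta_\eps(x-\beta(t))]$ and let $\eps\to0$. This shows that the distribution $w'+G_\beta-G_\alpha$ is a measure of mass at most $|\dv V|(Q)$.
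\end{proof}

Let $A,B$ be as in Lemma \ref{lem:cross}. Let $\sigma\ge0$ be dominated by one of the measures $(\dv A)^\pm$ and by one of $(\dv B)^\pm$. Disintegrate $\omega_A$ and $\omega_B$ with respect to the corresponding endpoints, and set
\[
\pi=\int\omega_A^z\otimes\omega_B^z\dif\sigma(z).
\]
This is a measure on pairs $p=(\alpha_p,\beta_p)$ of curves with a common endpoint $z_p=(t_p,x_p)$. Its marginals are dominated by $\omega_A$ and $\omega_B$, and the law of $z_p$ is dominated by $\sigma$. We call $\pi$, or any non-zero restriction of it, a \emph{pairing over $\sigma$}. We denote by $\tilde A,\tilde B$ the fields generated by its marginals. By Lemma \ref{lem:cross},
\begin{equation}\label{eq:nocross}
\alpha_p\text{ and }\beta_q\text{ do not cross, for }\pi\otimes\pi\text{-a.e.\ }(p,q).
\end{equation}

\section{Structure of the kinetic measures}\label{sec:str}
By a \emph{Lipschitz graph} we always mean a set $\{x=\xi(t)\}$ with $\xi$ Lipschitz. A set is \emph{rectifiable} if countably many $C^1$ arcs cover it up to an $\Ha$-null set.

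\begin{thm}\label{thm:main}
Let $f$ be continuous and let $u$ be a quasi-entropy solution. There are a countable union $J\subset\Omega$ of $C^1$ arcs, a Borel unit normal $n$ on $J$, and Borel functions $u^\pm:\Omega\to[0,1]$ such that, for every $\eta\in C^2(\R)$,
\begin{equation}\label{eq:main}
\mu_\eta=\Big(\int\eta'\dif\lambda_z\Big)\,m\llcorner J^c+\big(\Phi_\eta(u^+)-\Phi_\eta(u^-)\big)\cdot n\,\Ha\llcorner J .
\end{equation}
Here $\lambda_z$ is the uniform probability measure on the segment with endpoints $u^\pm(z)$, a Dirac mass if they coincide. For $|m|$-a.e.\ $z\in J^c$, the flux $f$ is affine on this segment.
\end{thm}

We first prove two rectifiability results for forward fields, then we study traces, and finally we combine the three.

\subsection{Common sources}
\begin{prop}\label{prop:A}
If $A,B$ are disjoint forward fields, then $(\dv A)^+\wedge(\dv B)^+$ and $(\dv A)^-\wedge(\dv B)^-$ are concentrated on countably many Lipschitz graphs.
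\end{prop}
\begin{proof}
By symmetry we consider only the first measure. By exhaustion, it is enough to show that every non-zero $\sigma\le(\dv A)^+\wedge(\dv B)^+$ charges some Lipschitz graph.

\step{1} \emph{An ordered family.} Take a pairing $\pi$ over $\sigma$, so that $\alpha_p$ and $\beta_p$ both start at $z_p$. For a.e.\ $p$ we have $\alpha_p(t)\neq\beta_p(t)$ at almost every common time, because $A$ and $B$ are disjoint. So the two curves are strictly separated by a rational point at some rational time. After restricting $\pi$ and possibly exchanging $A$ and $B$, there are fixed $\bar t,\bar x$ with $t_p<\bar t$ and $\alpha_p(\bar t)<\bar x<\beta_p(\bar t)$ for a.e.\ $p$. By \eqref{eq:nocross},
\begin{equation}\label{eq:order}
\alpha_p\le\beta_q\quad\text{on }[t_p\vee t_q,\bar t\,],\qquad\text{for }\pi\otimes\pi\text{-a.e.\ }(p,q).
\end{equation}

\step{2} \emph{The stream function.} In $\{t<\bar t\}$ the field $\tilde A-\tilde B$ is divergence free. Hence it equals $(H_x,-H_t)$ for a Lipschitz function $H$ vanishing outside a bounded set. By disjointness and \eqref{eq:fw},
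\begin{equation}\label{eq:HJ}
|H_t|\le\eps+C_\eps|H_x|\qquad\text{a.e.}
\end{equation}
Let $M(t)=\pi(\{t_p<t\})$. For a.e.\ $t<\bar t$, the functions $\tilde A^t(t,\cdot)$ and $\tilde B^t(t,\cdot)$ are the densities of the laws of $\alpha_p(t)$ and $\beta_p(t)$ under $\pi\llcorner\{t_p<t\}$. Both laws have mass $M(t)$, and by \eqref{eq:order} the first lies to the left of the second. So $H(t,\cdot)$ is non-decreasing up to its maximum value $M(t)$, and non-increasing afterwards. By the continuity of $H$ and the monotonicity of $M$, this holds for every $t<\bar t$. In particular $M$ is Lipschitz, and the law of $t_p$ is $M'\Le^1$.

For a.e.\ $q$, \eqref{eq:order} gives $\alpha_p(t_q)\le x_q\le\beta_p(t_q)$ for a.e.\ $p$ with $t_p<t_q$. Since the law of $t_q$ is absolutely continuous, we conclude that
\begin{equation}\label{eq:max}
H(z_q)=M(t_q)\quad\text{and}\quad M'(t_q)>0\qquad\text{for $\pi$-a.e.\ }q .
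\end{equation}

\step{3} \emph{The maximum points move at finite speed.} Fix $t_0<\bar t$ with $c=M'(t_0)>0$. For small $r>0$ let $G=(H-M(t_0-2r))^+$ on the strip $[t_0-2r,t_0+r]\times\R$. Then $G(t_0-2r,\cdot)=0$ and
\[
\int_\R|G_x|\dif x\le 8cr\ \text{ for every }t,\qquad \max G(t,\cdot)>\frac{cr}2\ \text{ for }|t-t_0|\le r .
\]
The set $E=\{|t-t_0|\le r,\ G>cr/2\}$ is relatively open, and its time sections are non-empty intervals. So $E$ is connected, and its projection on the $x$-axis is a bounded interval $I$. This interval contains all maximum points of $H(t,\cdot)$ for $|t-t_0|\le r$.

For $x\in I$ we have $\int|G_t(t,x)|\dif t\ge cr/2$. The function $G$ also satisfies \eqref{eq:HJ}. Integrating over $[t_0-2r,t_0+r]\times I$ we find
\[
\frac{cr}2|I|\le3r\eps|I|+24\,C_\eps c\,r^2 .
\]
The choice $\eps=c/12$ gives $|I|\le96\,C_\eps r$.

\step{4} Let $S$ be the set of points $z_q$ satisfying \eqref{eq:max}. By Step 3, for each $(t_0,x_0)\in S$ there is $\nu\in\mathbb N$ such that $|x-x_0|\le\nu|t-t_0|$ for all $(t,x)\in S$ with $|t-t_0|\le1/\nu$. The points with a given $\nu$ in a given time interval of length $1/\nu$ lie on one Lipschitz graph. So countably many Lipschitz graphs cover $S$, and $\sigma$ charges one of them.
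\end{proof}

\subsection{Sinks meeting sources}
A measure dominated by $(\dv A)^-$ and $(\dv B)^+$ need not be rectifiable, as Example \ref{ex} will show. It is rectifiable if the two supports are separated in the following sense.

\begin{prop}\label{prop:B}
Let $A,B$ be forward fields. Assume that there are $\Psi_1,\Psi_2\in\DM$ with $\Psi_i=0$ a.e.\ on $\{A^t>0\}$ and $\Psi_i=e_i$ a.e.\ on $\{B^t>0\}$. Then $(\dv A)^-\wedge(\dv B)^+$ is concentrated on a rectifiable set.
\end{prop}
\begin{proof}
The fields $A,B$ are disjoint. Let $0\ne\sigma\le(\dv A)^-\wedge(\dv B)^+$; we show that $\sigma$ charges a curve of finite length.

\step{1} Take a pairing $\pi$ over $\sigma$, so that $\alpha_p$ ends and $\beta_p$ starts at $z_p$. After restricting $\pi$, there are $t_1<t_2$ such that the concatenation $\gamma_p$ of $\alpha_p$ and $\beta_p$ is defined on $[t_1,t_2]$. We may also assume that the points $z_p$ lie in a compact subset of $\Omega\cap\Sigma$, where $\Sigma=(t_1,t_2)\times\R$.

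In $\Sigma$ the field $\tilde A+\tilde B$ is divergence free. So it equals $(H_x,-H_t)$, where $H$ is Lipschitz and $H(t,\cdot)$ increases from $0$ to the total mass $M$ of $\pi$. For a.e.\ $t$, $H(t,\cdot)$ is the distribution function of $\gamma_p(t)$.

By Proposition \ref{prop:lag}(2), $H$ has a constant value $h_p$ along a.e.\ $\gamma_p$. Since $H(t,\cdot)$ is continuous, the law of $h_p$ is $\Le^1\llcorner(0,M)$. For all but countably many $h\in(0,M)$, the set $\{H(t,\cdot)=h\}$ is a single point for every rational $t\in(t_1,t_2)$. Thus $h_p$ determines $\gamma_p$. It also determines $t_p$, because $\gamma_p$ lies in $\{A^t>0\}$ for a.e.\ $t<t_p$ and in $\{B^t>0\}$ for a.e.\ $t>t_p$. Hence $z_p=Z(h_p)$ a.e., for a measurable map $Z:(0,M)\to\R^2$.

\step{2} Let $\phi\in C_c^\infty(\Omega\cap\Sigma)$ and $W=\phi_t\Psi_2-\phi_x\Psi_1\in\DM$. We have $\tilde B=\mathbf 1_{\{B^t>0\}}(H_x,-H_t)$, and $\nabla H=0$ a.e.\ where $A=B=0$. Therefore $\tilde B\cdot\nabla\phi=W\cdot\nabla H$ a.e. For $\zeta\in C_c^1(0,M)$,
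\[
\begin{aligned}
\int_0^M\zeta'(h)\,\phi(Z(h))\dif h&=-\int\zeta'(h_p)\int_{t_p}^{t_2}\frac{\mathrm d}{\mathrm dt}\phi(t,\beta_p(t))\dif t\dif\pi\\
&=-\int\zeta'(H)\,\tilde B\cdot\nabla\phi=-\int W\cdot\nabla[\zeta(H)]=\int\zeta(H)\dif(\dv W).
\end{aligned}
\]
The last term is at most $C_\phi\|\zeta\|_\infty$, so $\phi\circ Z\in BV(0,M)$. Choose $\phi$ equal to $t$, and then to $x$, near the points $z_p$. We find that $Z$ agrees a.e.\ with a function of finite variation. The range of such a function lies in a curve of finite length, which $\sigma$ therefore charges.
\end{proof}

\subsection{Traces}
Let $\Gamma$ be the graph of a $C^1$ function of $t$ or of $x$, dividing an open rectangle of $\Omega$ in two. Let $U$ be one side, $n$ the unit normal pointing into $U$, and $e$ the unit vector along the axis of the dependent variable that points into $U$. If $A\in\DM$, approximating $\mathbf 1_U$ by functions that are piecewise linear in the direction $e$ gives, in the rectangle,
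\begin{equation}\label{eq:trace}
\begin{gathered}
\dv(\mathbf 1_UA)=(\dv A)\llcorner U+T_A\,\Ha\llcorner\Gamma,\\
T_A(z)=\text{weak}^*\text{-}\lim_{\eps\to0}\frac1\eps\int_0^\eps A(z+se)\cdot n(z)\dif s .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:trace}
If $A,B$ are disjoint forward fields, then $T_AT_B=0$ $\Ha$-a.e.\ on $\Gamma$.
\end{lemma}
\begin{proof}
Replace $A,B$ by $\mathbf 1_UA,\mathbf 1_UB$. On the set where $n=\pm e_1$, the traces $T_A,T_B$ cannot have opposite signs. This set meets every Lipschitz graph in an $\Ha$-null set, so the claim follows there from Proposition \ref{prop:A}.

Near any other point we may assume, after a reflection in $x$, that $\Gamma=\{x=\xi(t)\}$ and $U=\{x>\xi(t)\}$. Almost every curve of $A$ or $B$ then lies strictly to the right of $\xi$ for a.e.\ $t$. If the claim fails, there is a pairing over a non-zero measure $\sigma\ll\Ha\llcorner\Gamma$. The law of $t_p$ is then absolutely continuous. Up to symmetries there are two cases.

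Suppose that both curves start at $z_p$. As in Step 1 of Proposition \ref{prop:A}, we may assume \eqref{eq:order}. For a.e.\ $(p,q)$ with $t_p<t_q$ we get $\xi(t_q)<\alpha_p(t_q)\le\beta_q(t_q)=\xi(t_q)$, which is absurd.

Suppose that $\alpha_p$ ends and $\beta_p$ starts at $z_p$. After a restriction, they are defined on $[t_1,t_p]$ and $[t_p,t_2]$ for fixed $t_1,t_2$. For a.e.\ $(p,q)$ with $t_q<t_p$ we get $\alpha_p(t_q)>\xi(t_q)=\beta_q(t_q)$ and $\alpha_p(t_p)=\xi(t_p)<\beta_q(t_p)$. This contradicts \eqref{eq:nocross}.
\end{proof}

Trace theorems without non-degeneracy are due to Panov \cite{Pan} and to Kwon and Vasseur \cite{KV}. The version that we need follows quickly from Lemma \ref{lem:trace}.

\begin{prop}\label{prop:jump}
Let $u$ be a quasi-entropy solution. There are Borel functions $u^\pm:\Gamma\to[0,1]$ such that, for every $k\in K$,
\begin{equation}\label{eq:jump}
m_k\llcorner\Gamma=\big(F(u^+\vee k)-F(u^-\vee k)\big)\cdot n\,\Ha\llcorner\Gamma .
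\end{equation}
If $f$ is affine on no subinterval of $[0,1]$, then $u^\pm$ are strong traces: as $\eps\to0$, $\frac1\eps\int_0^\eps|u(z\pm se)-u^\pm(z)|\dif s\to0$ in $L^1_{\rm loc}(\Gamma)$.
\end{prop}
\begin{proof}
Along a subsequence, the probability measures $\frac1\eps\int_0^\eps\delta_{u(z+se)}\dif s$ converge to a Young measure $\tau_z$ on $\Gamma$. Fix $z$, write $\tau=\tau_z$ and $g=F\cdot n(z)$, and set
\[
G^+(k)=\int\big(g(v\vee k)-g(k)\big)\dif\tau,\qquad G^-(k)=\int\big(g(k)-g(v\wedge k)\big)\dif\tau .
\]
For $k\in K$ these are the traces of $P_k$ and $N_k$. By Lemma \ref{lem:trace}, for a.e.\ $z$ we have $G^+G^-=0$ on $K_0$, hence everywhere by continuity. Note also that $G^+-G^-+g$ is constant. We claim that $g$ is constant on the convex hull $[v_1,v_2]$ of $\operatorname{supp}\tau$.

Suppose that $G^+=0$ on a compact interval $I\subset(v_1,v_2)$. Let $k\le l$ be points of $I$ where $g|_I$ attains its two extreme values. Then
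\[
0=G^+(k)-G^+(l)=\int_{(k,l]}\big(g(v)-g(k)\big)\dif\tau+\tau((l,1])\big(g(l)-g(k)\big).
\]
The two terms on the right cannot have opposite signs, and $\tau((l,1])>0$. So $g$ is constant on $I$. The same holds, symmetrically, if $G^-=0$ on $I$.

Near a point of $(v_1,v_2)$ where $G^+\ne0$ we have $G^-=0$, so $g$, and with it $G^+$, is locally constant. A continuous function on an interval which is locally constant wherever it is non-zero is constant. Hence $G^+$ is constant on $(v_1,v_2)$. So is $G^-$, and the claim follows.

Let $u^+(z)$ be the barycentre of $\tau_z$. By the claim, $T_{F(u\vee k)}=F(u^+\vee k)\cdot n$ for every $k\in K$. Define $u^-$ in the same way from the other side. Adding the two identities \eqref{eq:trace} gives \eqref{eq:jump}.

If $f$ is affine on no interval, then $g$ is constant on no interval, so $\tau_z=\delta_{u^+(z)}$. The values $g(u^+\vee k)$, $k\in K_0$, then determine $u^+$, which is therefore independent of the subsequence. Convergence to a Dirac Young measure is the stated strong convergence.
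\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We compute $m_k$ for a.e.\ $k$ and then use \eqref{eq:super}.

\step{1} \emph{The set $J$.} By exhaustion, there is a countable union $J$ of $C^1$ graphs such that $|m_k|(\Gamma\setminus J)=0$ for every $k\in K_0$ and every $C^1$ arc $\Gamma$. At a point of $J$, define $n$ and $u^\pm$ by Proposition \ref{prop:jump}, using the first graph that contains the point.

The density in \eqref{eq:jump} is continuous in $k$, so $|m_k|(\Gamma\setminus J)=0$ for all $k\in K$. Since $|m_k|\ll\Ha$,
\begin{equation}\label{eq:unrect}
m_k\llcorner J^c\text{ vanishes on rectifiable sets, for every }k\in K .
\end{equation}
Write $m^d=m\llcorner J^c$. In the next three steps ``a.e.'' refers to $|m^d|$.

\step{2} \emph{The productions off $J$ are multiples of the source.} Apply Proposition \ref{prop:A} to $P_k$ and $N_k$, for $k\in K$. By \eqref{eq:unrect}, the restrictions of $m_k$ and $m_k-m$ to $J^c$ have no common positive part and no common negative part. This means that
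\[
m_k\llcorner J^c=\theta_k\,m^d,\qquad(\dv N_k)\llcorner J^c=(\theta_k-1)\,m^d,\qquad0\le\theta_k\le1 .
\]
Here $\theta_k=1$ for $k\le0$ and $\theta_k=0$ for $k\ge1$.

\step{3} \emph{The shape of $k\mapsto\theta_k$.} Let $l\in K$, and let $A=\sum c_iN_{k_i}$ be a finite sum with $k_i\in K$, $k_i\le l$, and $\sum c_i(k_i-v)^+>0$ for all $v<l$. Then $A$ is forward and disjoint from $P_l$. Proposition \ref{prop:A} and \eqref{eq:unrect} give
\begin{equation}\label{eq:sign}
\theta_l>0\quad\Longrightarrow\quad\sum c_i(1-\theta_{k_i})\ge0\qquad\text{a.e.}
\end{equation}
The choice $A=N_l-N_k$ shows that $\theta_l\le\theta_k$ a.e.\ for $k<l$ in $K$.

For $j<k<l$ in $K_0$ put $\Delta=(l-k)\theta_j-(l-j)\theta_k+(k-j)\theta_l$. Apply \eqref{eq:sign} to $A=D-(0,c_0)+\eps N_l$, with $D$ as in \eqref{eq:D}, and let $\eps\downarrow0$. We obtain $\Delta\le0$ a.e.\ on $\{\theta_l>0\}$. In the same way, comparing the disjoint forward fields $D+\eps P_j$ and $N_j$, we obtain $\Delta\ge0$ a.e.\ on $\{\theta_j<1\}$.

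On $J^c$ define
\[
u^-=\inf\{k\in K_0:\theta_k<1\},\qquad u^+=\sup\{k\in K_0:\theta_k>0\}.
\]
At a.e.\ point, $u^-\le u^+$, and $k\mapsto\theta_k$ equals $1$ below $u^-$ and $0$ above $u^+$. It is concave on $K_0\cap(-\infty,u^+)$ and convex on $K_0\cap(u^-,\infty)$. If $u^-<u^+$, it therefore extends continuously to $\R$ and is affine on $[u^-,u^+]$. By monotonicity we conclude that, for every $k\in K$,
\begin{equation}\label{eq:theta}
\theta_k(z)=\lambda_z((k,\infty))\qquad\text{for a.e.\ $z$ outside }\{u^-=u^+=k\}.
\end{equation}
The exceptional set is negligible for all but countably many $k$.

\step{4} \emph{The flux is affine on $[u^-,u^+]$.} Let $j<l$ in $K_0$ be such that $f$ is not affine on $[j,l]$, and take $\Psi_1,\Psi_2$ as in \eqref{eq:Psi}. Proposition \ref{prop:B} applies to $(A,B)=(N_j,P_l)$. It also applies to $(P_l,N_j)$, with the fields $e_i-\Psi_i$. By \eqref{eq:unrect},
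\[
\min\{1-\theta_j,\theta_l\}\,(m^d)^+=\min\{1-\theta_j,\theta_l\}\,(m^d)^-=0 .
\]
So $\{u^-<j<l<u^+\}$ is negligible. There are countably many such pairs $j,l$, and $f$ is continuous. Hence $f$ is affine on $[u^-,u^+]$ a.e.

\step{5} We have proved that, for $\Le^1$-a.e.\ $k$,
\begin{equation}\label{eq:mk}
m_k=\lambda_z((k,\infty))\,m\llcorner J^c+\big(F(u^+\vee k)-F(u^-\vee k)\big)\cdot n\,\Ha\llcorner J .
\end{equation}
Insert this in \eqref{eq:super}, together with \eqref{eq:jump} for $m=m_0$. Fubini's theorem applies by Proposition \ref{prop:kin}, and \eqref{eq:taylor} gives \eqref{eq:main}. \qed

\subsection{Concentration}
Let $\Pi:\Omega\times[0,1]\to\Omega$ be the projection. For pairs satisfying \eqref{eq:kin}, write $(\hat\mu_0,\hat\mu_1)\preceq(\mu_0,\mu_1)$ if $\hat\mu_1^\pm\le\mu_1^\pm$ and $\Pi_\sharp|\hat\mu_0|\le\Pi_\sharp|\mu_0|$.

\begin{coro}\label{cor:conc}
Let $f$ be continuous and let $u$ be a quasi-entropy solution.
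\begin{enumerate}
\item Equation \eqref{eq:kin} holds with $\mu_0=m\otimes\lambda_z$ and with a measure $\mu_1$ such that $\Pi_\sharp|\mu_1|$ is concentrated on countably many Lipschitz graphs.
\item If $m=0$, then every $\mu_\eta$ is concentrated on these graphs.
\item For every pair that is minimal for $\preceq$, the measure $\Pi_\sharp|\mu_1|$ is concentrated on $J$.
\end{enumerate}
\end{coro}
\begin{proof}
Let $\mu_1=\big(\lambda_z((k,\infty))\,m-m_k\big)\otimes\mathrm dk$ on $\Omega\times[0,1]$. It is locally finite by Proposition \ref{prop:kin}, and \eqref{eq:kin} follows from \eqref{eq:super}. Let $\ell_z$ be the chord of $f$ through $u^\pm(z)$. By \eqref{eq:mk},
\[
\mu_1=\sgn(u^+-u^-)\,n^x\,(f-\ell_z)(k)\,\mathbf 1_{\{k\text{ between }u^-\text{ and }u^+\}}\ \Ha\llcorner J\otimes\mathrm dk .
\]
Countably many Lipschitz graphs cover $J\cap\{n^x\ne0\}$. This proves (1) and (2).

For (3), keep the given pair on $J\times[0,1]$ and replace it by $(m\otimes\lambda_z,0)$ on $J^c\times[0,1]$. The new pair satisfies \eqref{eq:kin} by \eqref{eq:main}. It precedes the given one because $|m|\le\Pi_\sharp|\mu_0|$. By minimality, $\mu_1$ is unchanged.
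\end{proof}

\begin{remark}
Item (3) is \cite[Theorem 4.5]{AMT} for an arbitrary continuous flux. Indeed, a locally finite measure concentrated on $J$ has positive upper $1$-density at almost all of its points. In \cite{AMT} the order is written with $|\hat\mu_0|\le|\mu_0|$, but it must be read after projection, as above. Otherwise, for $u=t$ on $(0,1)\times\R$, the pair $\mu_0=\Le^2\otimes\delta_0$, $\mu_1=-\Le^3\llcorner\{0<v<t\}$ would be minimal, with $\mu_1$ absolutely continuous.
\end{remark}

\section{Lebesgue points}\label{sec:leb}
We now identify the value that appears in the diffuse term.

\begin{thm}\label{thm:leb}
Let $f$ be continuous and affine on no subinterval of $[0,1]$, and let $u$ be a quasi-entropy solution. Then $|m|$-a.e.\ point of $J^c$ is a Lebesgue point of $u$. Formula \eqref{eq:volpert} holds, with $\tilde u$ the Lebesgue value and $u^\pm$ the strong traces of Proposition \ref{prop:jump}.
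\end{thm}
\begin{proof}
By Theorem \ref{thm:main}, $u^-=u^+=:\tilde u$ holds $|m|$-a.e.\ on $J^c$. We have to show that $\tilde u$ is the Lebesgue value. As in \cite[Lemma 4.6]{Mar23} and \cite[Section 4]{AMT}, the starting point is that a curve in $\{u>k\}$ forces either positive density or entropy production.

\step{1} \emph{Choice of the point.} For $k\in K_0$, on the set $J^c\cap\{\tilde u>k\}$ we have $\dv N_k=0$ and $\dv P_k=m$. We use Besicovitch's differentiation theorem, the bound $|m|(Q_r(z))=O(r)$, and Proposition \ref{prop:lag} for $P_k$. For $|m|$-a.e.\ $z\in J^c$ and all $k\in K_0$ with $k<\tilde u(z)$ they give:
\begin{itemize}
\item[(a)] $|\dv N_k|(Q_r(z))=o(r)$;
\item[(b)] $z$ is an endpoint of a curve, regular for $u$, along which $u>k$ for a.e.\ $t$.
\end{itemize}
Fix such a point, say $z=0$, and levels $0<k_0<k_1<k_2<k_3<\tilde u(0)$ in $K_0$. We prove that $\int_{Q_r}(k_0-u)^+=o(r^2)$. Together with the symmetric statement for levels above $\tilde u(0)$, this gives the theorem.

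Suppose that it fails along a sequence $r\to0$. Rescale $u$ to $u(r\,\cdot)$, together with all fields and their representations. Let $A=N_{k_0}$ and $B=P_{k_1}-P_{k_2}$; these are disjoint forward fields. Let $D$ be as in \eqref{eq:D} for $(j,l)=(k_0,k_1)$, with $c_0\neq0$. Let $\Psi_i$ be as in \eqref{eq:Psi} for $(j,l)=(k_2,k_3)$. The divergences of all these fields are linear combinations of measures $\dv N_k$ with $k\le k_3$. By (a), their mass on any bounded set tends to $0$. By assumption, $\int_{Q_1}A^t\ge\delta>0$.

\step{2} \emph{After decreasing $\delta$, also $\int_{Q_1}B^t\ge\delta$ for small $r$.} Otherwise $|\{u>k_2\}\cap Q_1|\to0$ along a subsequence, so that $\Psi_i\to0$ in $L^1(Q_1)$. Almost every line $\{x=\text{const}\}$ is regular for $u$. Choose such lines $x=x_0$, with $x_0\in(-1,-\frac12)$ depending on $r$, so that $\int_{-1}^1|\Psi_i(t,x_0)|\dif t\to0$ for $i=1,2$. Set
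\[
\psi_i(t,x)=\int_{x_0}^x\Psi_i^t(t,y)\dif y .
\]
These functions tend to $0$ in $L^1(Q_1)$ and are uniformly Lipschitz in $x$. Apply Lemma \ref{lem:bal} to a countable dense family of regular lines. It shows that, outside a null set of times, the $\psi_i$ are uniformly Lipschitz in $t$ up to an error $o(1)$. So they tend to $0$ uniformly outside that set of times.

Let $\beta$ be the rescaled curve given by (b) for $k=k_3$. Follow it from the origin until the time $s$ at which it first reaches $\partial Q_{1/2}$. Along $\beta$ we have $\Psi_i=e_i$. Lemma \ref{lem:bal}, applied to $\alpha\equiv x_0$ and $\beta$, gives $\beta(s)\to0$ for $i=1$ and $s\to0$ for $i=2$. This contradicts $(s,\beta(s))\in\partial Q_{1/2}$.

\step{3} \emph{Long curves.} A curve spends time at most $2$ in $Q_1$. So the curves of $A$ that meet $Q_1$ have measure at least $\delta/2$. Given $T\ge1$ and $R>T$, call such a curve \emph{bad} unless it is defined on $[-T,T]$ and satisfies $|\gamma|<R$ there.

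A bad curve either has an endpoint in $[-T,T]\times[-R,R]$, or travels a horizontal distance at least $R-1$ within this rectangle. The curves of the first kind have measure $o(1)$. Let $\kappa$ be the measure of those of the second kind. Integrating \eqref{eq:fw} over the rectangle, for the field that they generate, gives
\[
(R-1)\kappa\le4TR\eps+2TC_\eps\kappa .
\]
If $R\ge2+4TC_\eps$, then $\kappa\le8T\eps$. The constants $C_\eps$ do not depend on $r$. So there is $R(T)$ such that, for small $r$, the bad curves have measure less than $\delta/4$. The same holds for $B$.

\step{4} Choose $T\ge1$ with $|c_0|T>2R(1)\|D\|_\infty+1$, and apply Step 3 with both $1$ and $T$. For small $r$, each of $A$ and $B$ has a set of curves of positive measure that are bounded by $R(1)$ on $[-1,1]$ and by $R(T)$ on $[-T,T]$. By Lemma \ref{lem:cross} we can pick among them a curve $\alpha$ of $A$ and a curve $\beta$ of $B$ that do not cross. We may assume that both are regular for $u$, that $D=0$ a.e.\ along $\alpha$, and that $D=(0,c_0)$ a.e.\ along $\beta$.

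The function $w(t)=\int_{\alpha(t)}^{\beta(t)}D^t\dif x$ does not change sign, because $D^t\ge0$. Moreover $|w|\le2R(1)\|D\|_\infty$ on $[-1,1]$. But Lemma \ref{lem:bal} gives
\[
w(s_2)-w(s_1)=-c_0(s_2-s_1)+o(1)\qquad\text{for a.e.\ }s_1,s_2\in[-T,T].
\]
By the choice of $T$, the function $w$ takes both signs. This is a contradiction.
\end{proof}

\section{Sharpness and an application to rough fluxes}\label{sec:app}
The average in \eqref{eq:main} cannot be replaced by a point value as soon as $f$ has an affine piece.

\begin{exmp}\label{ex}
Let $f$ be affine on $[a,b]\subset[0,1]$, with $a<b$. After a Galilean change of variables we may assume that $f$ is constant there. Let $g:\R\to\R$ be continuous and almost nowhere approximately differentiable, and set $u=a+(b-a)\mathbf 1_{\{t>g(x)\}}$. Then $u$ is a quasi-entropy solution, with
\[
m=(b-a)\,(g,\mathrm{id})_\sharp\Le^1,\qquad\mu_\eta=\frac{\eta(b)-\eta(a)}{b-a}\,m .
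\]
The function $g$ agrees with a $C^1$ function only on null sets, so $m$ vanishes on every rectifiable set. Taking $\eta=v^2$ and $\eta=v^3$ shows that no function $\tilde u$ satisfies \eqref{eq:volpert}.
\end{exmp}

Together with Theorem \ref{thm:leb}, this gives a complete answer: \emph{for a continuous flux, Vol'pert's formula \eqref{eq:volpert} holds for all quasi-entropy solutions with values in $[0,1]$ if and only if $f$ is affine on no subinterval of $[0,1]$.}

Finally, Proposition \ref{prop:A} involves only two fields and uses no regularity in $(t,x)$. It therefore applies to a single entropy and to inhomogeneous equations.

\begin{coro}
Let $f:\Omega\times[0,1]\to\R$ be bounded and Borel, with a modulus of continuity in the last variable that does not depend on $z$. Let $u_1,u_2:\Omega\to[0,1]$ solve $\partial_tu+\partial_xf(z,u)=m$ with the same distribution $m$. If
\[
\mu=\partial_t|u_1-u_2|+\partial_x\big[\sgn(u_1-u_2)\big(f(z,u_1)-f(z,u_2)\big)\big]
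\]
is a locally finite measure, then it is concentrated on countably many Lipschitz graphs.
\end{coro}
\begin{proof}
The field $V=\big(u_1-u_2,\ f(z,u_1)-f(z,u_2)\big)$ is divergence free. Hence $A=\mathbf 1_{\{u_1>u_2\}}V$ and $B=-\mathbf 1_{\{u_1<u_2\}}V$ both have divergence $\mu/2$. They are disjoint forward fields, and Proposition \ref{prop:A} applies.
\end{proof}

In particular, take $m=0$, $f=f(v)$ and $u_2$ constant. For any bounded weak solution of a conservation law with continuous flux, a Kruzhkov entropy production is concentrated on countably many Lipschitz graphs as soon as it is a measure. No assumption on the other entropies is needed.

\end{document}
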